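\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ass}{Assumption}
\renewcommand{\theAss}{\Roman{Ass}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\widetilde G}

\title{Marginal triviality of the XY and two-component\\ $|\varphi|^4$ models in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nearest-neighbour XY model and the two-component $|\varphi|^4$ model on $\Z^4$ have only Gaussian scaling limits, at the critical point or on approach to it from high temperature. The estimate is uniform in the bare parameters, and the renormalised coupling constant tends to zero. This extends to a continuous symmetry the theorem of Aizenman and Duminil-Copin for one-component spins. The proof is a black box for weighted random walks. Its main input is a new correlation inequality, obtained by using Ginibre's duplicated system as an inner product, which takes over the role of the switching lemma for random currents.
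\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Background and motivation}

Seen on a large scale near its critical point, the spin field of a short-range ferromagnet on $\Z^d$ should be Gaussian when $d\ge4$. For $d>4$ and spins with one or two components, this goes back to Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro}. For models with a small parameter, the black box of Duminil-Copin, Markar, Panis and Slade \cite{DMPS} adds near-critical bounds on the two-point function, with the XY and $|\varphi|^4$ models among its applications. These arguments do not reach $d=4$.

Four is the dimension that matters for quantum field theory. The lattice $|\varphi|^4$ model regularises a scalar field in space-time, and \emph{triviality} is the assertion that no tuning of its parameters leaves an interaction in the continuum limit. Aizenman and Duminil-Copin \cite{ADC} proved triviality for one component. For two components, that is, for the complex scalar field and the XY model, the problem has to our knowledge remained open beyond weak coupling. We settle it here.

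In the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS}, the failure of Wick's rule is bounded by the probability that two independent weighted walks meet. In four dimensions, the expected number of meetings of two macroscopic walks is bounded, but is not known to be small. We use a dichotomy. If the walks are sparse, then this expectation is small after all. If they are dense, we show that they are also dense at intermediate scales, and that distant scales are almost uncorrelated. Two walks which start from adjacent sites are then unlikely to avoid each other. This makes meetings rare, because two walks traced backwards from their first meeting do avoid each other.

\subsection{Main result: the black box}

We write $|x|$ for the supremum norm, $\Lambda_n=\{x\in\Z^4:|x|\le n\}$, and
\[
g(x)=(1\vee|x|)^{-2}.
\]

\begin{Def}[Defects and walks]
A \emph{defect} is a finitely supported function $t:\Z^4\to[0,\infty)$. A \emph{walk} $\omega$ from $x$ to $y$ is a nearest-neighbour path $x=x_0,\dots,x_n=y$, with $n\ge0$, together with holding times $s_0,\dots,s_n>0$. The symbol $\int_{x\to y}\D\omega$ stands for summation over paths and Lebesgue integration over holding times. We identify $\omega$ with the defect $\sum_is_i\delta_{x_i}$. In expressions such as $z\in t$ or $\omega\cap\omega'$, a defect stands for its support.
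\end{Def}

\begin{Def}[Weight system]
A \emph{weight system} is a measurable function $W_t(s)\ge0$ of two defects such that
\begin{equation}\label{eq:cocycle}
W_t(0)=1,\qquad W_t(s+s')=W_t(s)\,W_{t+s}(s'),
\end{equation}
and such that $W=W_0$ is invariant under the automorphisms of $\Z^4$. Its \emph{two-point functions} are
\[
G_t(x,y)=\int_{x\to y}W_t(\omega)\D\omega .
\]
We write $G(x,y)=G(y-x)=G_0(x,y)$ and $\chi_n=\sum_{x\in\Lambda_n}G(x)$.
\end{Def}

Reversal of walks shows that $G_t(x,y)=G_t(y,x)$. We impose two sets of conditions.

\begin{Ass}\label{ass:I}
The following hold for all defects $t,s,s'$ and all $x,y\in\Z^4$.
\begin{enumerate}
\item[(I.1)] (Monotonicity.) $G_{t+s}(x,y)\le G_t(x,y)$.
\item[(I.2)] (Attraction.) If $s\cap s'=\emptyset$, then $W_{t+s'}(s)\ge W_t(s)$.
\item[(I.3)] (Splitting inequality.) For every finitely supported $\alpha:\Z^4\to[0,\infty)$, the number
\[
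\mathcal D=G_t(x,y)-2\sum_u\alpha_uG_t(x,u)G_{t+s}(u,y)+2\sum_{u,u'}\alpha_u\alpha_{u'}G_t(x,u)G_{t+s}(u,u')G_t(u',y)
\]
is non-negative, and
\[
\Big|G_{t+s}(x,y)-\sum_u\alpha_uG_{t+s}(x,u)G_t(u,y)\Big|^2\le G_t(x,y)\,\mathcal D .
\]
\end{enumerate}
\end{Ass}

\begin{Ass}\label{ass:II}
There is a constant $C_0$ such that:
\begin{enumerate}
\item[(II.1)] $G(x)\le C_0\,g(x)$ for all $x$;
\item[(II.2)] $|G(y-u)-G(y)|\le C_0(|u|/|y|)^{1/2}g(y)$ for $y\ne0$ and $|u|\le|y|/4$;
\item[(II.3)] $\chi_N/N^2\le C_0\,\chi_n/n^2$ for all integers $1\le n\le N$.
\end{enumerate}
\end{Ass}

All of these conditions except (I.3) are familiar. For a Markovian walk and $s=0$, the ratio $\mathcal D/G_t(x,y)$ is the mean square deviation from $1$ of the occupation time weighted by $\alpha$. It is small when $\alpha$ is suitably normalised and spread over many scales. The content of (I.3) is that the same expression controls a walk with memory.

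The weight of intersecting pairs of walks is
\[
I(x,y;x',y')=\int_{x\to y}\int_{x'\to y'}W(\omega)W(\omega')\1_{\omega\cap\omega'\ne\emptyset}\D\omega'\D\omega,
\qquad
\mathcal I_L=\sum_{x,y,x',y'\in\Lambda_L}I(x,y;x',y').
\]
A first moment bound gives $\mathcal I_L\le CL^{12}$. The black box improves on it.

\begin{Thm}\label{thm:box}
Under Assumptions \textup{\ref{ass:I}} and \textup{\ref{ass:II}}, there are $c,C>0$, depending only on $C_0$, such that for every $L\ge3$,
\[
\mathcal I_L\le \frac{C\,L^{12}}{(\log\log L)^c}.
\]
\end{Thm}

\subsection{Application to two-component spin models}

\subsubsection{Results}

Let $\nu$ be either the uniform measure on the unit circle of $\R^2$ (the \emph{XY model}), or $e^{-\lambda|\varphi|_2^4-\mu|\varphi|_2^2}\D\varphi$ on $\R^2$ with $\lambda>0$ and $\mu\in\R$ (the \emph{$|\varphi|^4$ model}). Let $\langle\cdot\rangle_\beta$ be the limit, over boxes increasing to $\Z^4$, of the probability measures proportional to
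\[
\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}\varphi_x\cdot\varphi_y\Big)\prod_x\nu(\mathrm d\varphi_x)
\]
with free boundary conditions. As in \cite{DMPS}, the critical point $\beta_c=\beta_c(\nu)$ is the supremum of those $\beta$ for which the susceptibility is finite. Set
\[
\Sigma_L=\sum_{x,y\in\Lambda_L}\langle\varphi_x\cdot\varphi_y\rangle_\beta .
\]

\begin{Thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $\nu$ be as above, $0<\beta\le\beta_c$ and $L\ge3$. Let $f:\Lambda_L\to\R^2$ satisfy $|f_x|_2\le1$, and put $T=\Sigma_L^{-1/2}\sum_xf_x\cdot\varphi_x$. Then, for every $\zeta\in\mathbb C$,
\[
\Big|\langle e^{\zeta T}\rangle_\beta-e^{\zeta^2\langle T^2\rangle_\beta/2}\Big|\le\frac{C\,|\zeta|^4e^{|\zeta|^2}}{(\log\log L)^c}.
\]
\end{Thm}

No relation between $L$ and the correlation length is imposed, and $\nu$ may change with $L$. Critical and massive limits are therefore both covered, with any renormalisation of the bare parameters.

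\begin{Coro}[Triviality]\label{cor:limit}
Take any sequence $(\nu_k,\beta_k,L_k)$ with $0<\beta_k\le\beta_c(\nu_k)$ and $L_k\to\infty$. For $f\in C_c(\R^4;\R^2)$, let $\Phi_k(f)=\Sigma_{L_k}^{-1/2}\sum_xf(x/L_k)\cdot\varphi_x$. Then $\Phi_k(f)$ is tight for every $f$, and every subsequential limit of the finite-dimensional distributions of $\Phi_k$ is centred Gaussian.
\end{Coro}

Identify $\R^2$ with $\mathbb C$. For $\beta<\beta_c$ let $S(x,y)=\langle\varphi_x\bar\varphi_y\rangle_\beta$, and define
\begin{gather*}
\chi=\sum_xS(0,x),\qquad \xi_2^2=\frac1\chi\sum_x|x|_2^2S(0,x),\\
\chi_4=\sum_{y,x',y'}\big[S(0,y)S(x',y')+S(0,y')S(x',y)-\langle\varphi_0\varphi_{x'}\bar\varphi_y\bar\varphi_{y'}\rangle_\beta\big].
\end{gather*}

\begin{Coro}[Renormalised coupling]\label{cor:coupling}
There are absolute constants $c,C>0$ such that, whenever $\beta<\beta_c$ and $\xi_2\ge3$,
\[
0\le\frac{\chi_4}{\chi^2\xi_2^4}\le\frac{C}{(\log\log\xi_2)^c}.
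\]
\end{Coro}

\begin{Rem}
The rate is not optimal. The predicted order of the renormalised coupling is $1/\log\xi_2$, and the one-component bound in \cite{ADC} decays like a power of $\log L$. We do not identify the covariance of the limit. Our method does not apply to three or more components, for which Ginibre's inequalities are not available.
\end{Rem}

\subsubsection{Related work}

\paragraph{Random currents.}
The closest earlier result is \cite{ADC}. It treats the Ising and $\varphi^4$ models through the clusters of double random currents, the switching lemma, and a mixing theorem for currents. Panis \cite{Pan} extended that approach to long-range interactions. Two ideas below come from \cite{ADC}: the sliding-scale bound (II.3), and the device of moving a source through an intermediate point which is averaged over many scales.

\paragraph{Random walks.}
The representation we use is from \cite{BFS}. Fr\"ohlich \cite{Fro} derived from it the tree bound for two components. In $d=4$, this gives triviality when the two-point function is negligible compared with the free one. The case left open is the one expected to occur. Bounding the coupling by a probability of non-intersection is an idea of \cite{AG,ACF}. Our final second moment computation is modelled on the classical one for simple random walks in $\Z^4$ \cite{ET,Law}. The presentation as a black box follows \cite{DMPS}, whose treatment of the $|\varphi|^4$ model also rests on monotonicity properties of the same walks.

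\paragraph{Duplicated spins.}
The change of variables behind (I.3) is Ginibre's \cite{Gin}. Switching identities for the XY model were developed in \cite{EL} for the planar model. We have not seen the inequality (I.3) before.

\paragraph{Renormalisation group.}
At weak coupling, much sharper results are known for any number of components, including logarithmic corrections \cite{BBS,ST}. They do not cover the XY model or large $\lambda$.

\subsection{Guide to the paper}

Section~\ref{sec:walks} collects elementary facts about weighted walks. Section~\ref{sec:proof} deduces Theorem~\ref{thm:box} from three multiscale bounds, which are proved in Section~\ref{sec:multi}. Section~\ref{sec:appl} verifies Assumption~\ref{ass:I} for the spin models and proves Theorem~\ref{thm:main} and its corollaries. Assumption~\ref{ass:II} is verified in Appendix~\ref{app:G}, and Appendix~\ref{app:conv} contains a convolution estimate. In Sections~\ref{sec:walks}--\ref{sec:multi} both assumptions are in force, and the constants $c,C$ depend only on $C_0$.

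\section{Random walks: visits and intersections}\label{sec:walks}

\subsection{Cutting a walk}

Let $\int_{x\Rightarrow z}\D\gamma$ denote integration over the walks from $x$ to a neighbour of $z$, together with the empty walk, of mass one, if $x=z$. Put
\[
\tG(x,z)=\int_{x\Rightarrow z}W(\gamma)\D\gamma=\1_{x=z}+\sum_{v\sim z}G(x,v)\le Cg(x-z).
\]
Let $\ell_z(\omega)$ be the number of visits of $\omega$ to $z$. Cutting just before a visit, and using \eqref{eq:cocycle} and (I.1), we get
\begin{equation}\label{eq:A}
A_t(x,z,y):=\int_{x\to y}W_t(\omega)\ell_z(\omega)\D\omega
=\int_{x\Rightarrow z}W_t(\gamma)G_{t+\gamma}(z,y)\D\gamma\le\tG(x,z)G(z,y).
\end{equation}
By reversal, $A_t(x,z,y)=A_t(y,z,x)$. We write $A=A_0$ and
\[
H_s(x,y)=\sum_{w\in s}g(x-w)g(w-y).
\]

\begin{Lem}\label{lem:basic}
$(i)$ For all defects $t,s$,
\begin{equation}\label{eq:hit}
0\le G_t(x,y)-G_{t+s}(x,y)\le\sum_{w\in s}\tG(x,w)G(w,y)\le CH_s(x,y).
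\end{equation}
$(ii)$ If $\gamma$ and $\gamma'$ each range over all walks with prescribed endpoints, then
\begin{equation}\label{eq:product}
\iint\big(W(\gamma+\gamma')-W(\gamma)W(\gamma')\big)_+\D\gamma\D\gamma'
\le\iint W(\gamma)W(\gamma')\1_{\gamma\cap\gamma'\ne\emptyset}\D\gamma\D\gamma'.
\end{equation}
$(iii)$ We have $I(x,y;x',y')\le\sum_zI_z(x,y;x',y')$, where
\[
I_z(x,y;x',y')=\int_{x\Rightarrow z}\int_{x'\Rightarrow z}W(\gamma)W(\gamma')\1_{\gamma\cap\gamma'=\emptyset}\,G_\gamma(z,y)G_{\gamma'}(z,y')\D\gamma'\D\gamma .
\]
In particular,
\begin{equation}\label{eq:tree}
I_z(x,y;x',y')\le A(x,z,y)A(x',z,y')\le\tG(x,z)G(z,y)\tG(x',z)G(z,y').
\end{equation}
\end{Lem}

\begin{proof}
$(i)$ By (I.2), a walk which avoids $s$ has at least as much weight under $W_{t+s}$ as under $W_t$. The $W_t$-weight of the other walks is bounded using \eqref{eq:A}.

$(ii)$ The difference has non-positive integral by (I.1), so its positive part has no more mass than its negative part. By (I.2), the latter vanishes for disjoint walks. It never exceeds $W(\gamma)W(\gamma')$.

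$(iii)$ Let $z$ be the first site of $\omega$ which belongs to $\omega'$, and cut each walk just before its first visit to $z$. The two initial pieces are disjoint. Now integrate over the final pieces.
\end{proof}

\subsection{Walks with a distant endpoint}

Fix a large integer $R$. The symbol $\star$ denotes an endpoint which is averaged at scale $R$:
\[
h(\star)=R^{-2}\sum_{x\in\Lambda_R}h(x).
\]
Each occurrence of $\star$ is summed separately. Let $\kappa=G(0,\star)=\chi_R/R^2$. By (II.1),
\begin{equation}\label{eq:star}
G(x,\star)+\tG(\star,x)\le C\quad(x\in\Z^4),\qquad |G(x,\star)-\kappa|\le C|x|/R\quad(|x|\le R/2).
\end{equation}

Let $P_x$ be the measure $R^{-2}W(\omega)\D\omega$ on walks from $x$ which end in $\Lambda_R$. Its total mass is $G(x,\star)$. Its one- and two-point densities are
\[
p_x(z)=\int\ell_z\D P_x=A(x,z,\star),\qquad p_x(z,z')=\int\ell_z\ell_{z'}\D P_x .
\]
One or two applications of \eqref{eq:A} give
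\begin{equation}\label{eq:crude}
p_x(z)\le Cg(z-x),\qquad p_x(z,z')\le C\big(g(z-x)+g(z'-x)\big)g(z-z').
\end{equation}

The dichotomy concerns the two numbers
\[
X=A(\star,0,\star),\qquad Y=\sum_{v,v'\sim0}(P_v\otimes P_{v'})[\omega\cap\omega'=\emptyset].
\]
The first measures the density of a long walk. The second measures the avoidance of two walks which start next to each other. We have $I_0(\star,\star;\star,\star)\le X^2$ by \eqref{eq:tree}. Alternatively, we can bound $G_\gamma$ and $G_{\gamma'}$ by $G$ in the definition of $I_0$, and reverse $\gamma$ and $\gamma'$. The empty walks contribute $O(R^{-2})$. Thus
\begin{equation}\label{eq:dichotomy}
I_0(\star,\star;\star,\star)\le C\min\{X^2,\;Y+R^{-2}\}.
\end{equation}

\section{Proof of Theorem~\ref{thm:box}}\label{sec:proof}

\subsection{Reduction to multiscale bounds}

We use the parameters
\[
J=\log_2R,\quad a=(\log J)^{-1/30},\quad\eta=J^{-1/20},\quad m_1=\lceil a^{-6}\rceil,\quad m_2=\lfloor J^{1/4}\rfloor,
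\]
and the region $\mathcal A=\{z:2^{\sqrt J}<|z|\le\sqrt R\}$. Note that $\eta$ is eventually smaller than any power of $a$.

The next three propositions assume that $R$ exceeds a constant depending on $C_0$, and that
\begin{equation}\label{eq:dense}
X\ge a.
\end{equation}
Since $X\le C\kappa$ by \eqref{eq:A} and \eqref{eq:star}, this implies $ca\le\kappa\le C$.

\begin{Prop}[Density at intermediate scales]\label{prop:density}
For every integer $r\ge1$ with $8^{m_1}r\le R$,
\[
\sum_{r<|z|\le8^{m_1}r}g(z)\Big(p_0(z)+\sum_{v\sim0}p_v(z)\Big)\ge ca .
\]
\end{Prop}

\begin{Prop}[Regularity]\label{prop:reg}
For $v\sim0$ and $z\in\mathcal A$, we have $|p_v(z)-p_0(z)|\le\eta\,g(z)$.
\end{Prop}

\begin{Prop}[Decoupling of scales]\label{prop:dec}
For $v\sim0$ and $z,z'\in\mathcal A$ with $|z'|\ge32^{m_2}|z|$,
\[
p_v(z,z')\le\kappa^{-1}p_0(z)p_0(z')+\eta\,g(z)g(z').
\]
\end{Prop}

It is essential that the constant in front of $\kappa^{-1}p_0(z)p_0(z')$ is $1$. This is what makes intersections likely, rather than merely of positive probability.

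\subsection{Dense walks do not avoid each other}

\begin{Prop}\label{prop:avoid}
If $R$ is large and $X\ge a$, then $Y\le Ca^2$.
\end{Prop}

\begin{proof}
Let $\lambda_z=1/\log_2|z|$ and $S=\sum_{z\in\mathcal A}\lambda_zp_0(z)^2$. Every dyadic annulus contributes a bounded amount to $\sum_z g(z)^2$, so
\begin{equation}\label{eq:loglog}
\sum_{z\in\mathcal A}\lambda_zg(z)^2\le C\log J,\qquad S\le C\log J.
\end{equation}

We first bound $S$ from below. Apply Proposition~\ref{prop:density} with $r=2^j$, where $j$ runs over an arithmetic progression of step $3m_1$ in $[\sqrt J,J/2-3m_1]$. On the corresponding annulus, $\lambda_z\ge1/(2j)$. Summing over $j$ and using Proposition~\ref{prop:reg}, we obtain
\[
\sum_{z\in\mathcal A}\lambda_zg(z)p_0(z)\ge\frac{ca}{m_1}\log J-C\eta\log J\ge ca^7\log J.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:loglog},
\begin{equation}\label{eq:S}
S\ge ca^{14}\log J .
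\end{equation}

Fix $v,v'\sim0$, and let $P=P_v\otimes P_{v'}$ and
\[
N=\sum_{z\in\mathcal A}\lambda_z\ell_z(\omega)\ell_z(\omega').
\]
The total mass of $P$ is $\kappa^2+O(1/R)$. By Proposition~\ref{prop:reg}, $\int N\D P\ge S-C\eta\log J$. Also,
\[
\int N^2\D P=\sum_{z,z'\in\mathcal A}\lambda_z\lambda_{z'}\,p_v(z,z')\,p_{v'}(z,z').
\]
By Proposition~\ref{prop:dec}, the pairs whose norms differ by a factor of at least $32^{m_2}$ contribute at most $S^2/\kappa^2+C\eta a^{-1}(\log J)^2$. For the other pairs we may take $|z|\le|z'|$. By \eqref{eq:crude}, they contribute at most
\[
C\sum_{z\in\mathcal A}\lambda_z^2g(z)^2\sum_{|z'|\le32^{m_2}|z|}g(z-z')^2
\le C\sum_{z\in\mathcal A}\lambda_z^2g(z)^2(\log|z|+m_2)\le C\log J .
\]

Now let $\theta=S/\kappa^2$. In the expansion of $\int(N-\theta)^2\D P$, the three terms of size $S^2/\kappa^2$ cancel. Every term which carries a factor $\eta$ or $1/R$ is bounded. Hence
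\[
\theta^2P[N=0]\le\int(N-\theta)^2\D P\le C\log J .
\]
With \eqref{eq:S}, this gives $P[N=0]\le Ca^{-28}/\log J=Ca^2$. Finally, $N=0$ when the walks are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:box}}]
Whether or not $X\ge a$, it follows from \eqref{eq:dichotomy} and Proposition~\ref{prop:avoid} that
\[
I_0(\star,\star;\star,\star)\le Ca^2\le C(\log\log R)^{-1/15}.
\]
Let $K\ge2$ be an integer and $R=2KL$. We sum Lemma~\ref{lem:basic}$(iii)$ over endpoints in $\Lambda_L$. For $|z|\le KL$, translation by $-z$ moves these endpoints into $\Lambda_R$. For $|z|>KL$, we use \eqref{eq:tree}. The result is
\begin{align*}
\mathcal I_L&\le C(KL)^4R^8I_0(\star,\star;\star,\star)+CL^{16}\sum_{|z|>KL}g(z)^4\\
&\le CL^{12}\big(K^{12}(\log\log L)^{-1/15}+K^{-4}\big).
\end{align*}
It remains to take $K$ of order $(\log\log L)^{1/240}$. Bounded values of $L$ are absorbed into $C$.
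\end{proof}

\section{Proof of the multiscale bounds}\label{sec:multi}

Throughout this section, $R$ is large and \eqref{eq:dense} holds. We use the following bound from Appendix~\ref{app:conv}. If $d_-$ and $d_+$ are the smallest and the largest of the numbers $1\vee|x_i-x_j|$, for $1\le i<j\le3$, then
\begin{equation}\label{eq:conv}
\sum_wg(w-x_1)g(w-x_2)g(w-x_3)\le\frac{C}{d_-d_+}.
\end{equation}

\subsection{Averaging over many scales}

Given integers $m\ge a^{-3}$ and $r\ge1$ with $8^mr\le R$, define
\[
U=\{u:2^mr<|u|\le4^mr\},\quad B=\sum_{u\in U}G(u)^2,\quad\alpha_u=\frac{G(u)}B\1_{u\in U},\quad\eps=(a^3m)^{-1/2}.
\]
Thus $\sum_u\alpha_uG(u)=1$. Since $1/m\le\eps^2\le1$, an error of size $m2^{-m/2}$ is $O(\eps^2)$.

\begin{Lem}\label{lem:alpha}
We have $\alpha_u\le Cg(u)$, $\sum_u\alpha_ug(u)\le Cm$, and $\sum_u\alpha_uG(u,z)\le C$ for every $z$. For $|x|\le r$,
\begin{equation}\label{eq:alpha}
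\sum_u\alpha_u|G(x,u)-G(u)|\le C\eps^2,\qquad 2\sum_{u,u'}\alpha_u\alpha_{u'}G(x,u)G(u,u')\le1+C\eps^2 .
\end{equation}
\end{Lem}

\begin{proof}
Since $\kappa\ge ca$, (II.3) and (II.1) give $can^2\le\chi_n\le Cn^2$ for $1\le n\le R$. So there is an integer $k\le C\log(1/a)$ such that, for $2^k\le n\le R$, the sum of $G$ over $2^{-k}n<|u|\le n$ is at least $can^2$. By the Cauchy--Schwarz inequality, the sum of $G^2$ over this annulus is at least $ca^2$. The set $U$ contains $\lfloor m/k\rfloor$ disjoint annuli of this kind, and $k\le1/a$. Hence
\[
B\ge ca^3m=c\eps^{-2}.
\]
The first two claims follow, and (II.2) then gives the first bound in \eqref{eq:alpha}.

Next, for every $z$,
\begin{equation}\label{eq:GG}
\sum_{u\in U}G(u)G(u-z)\le\sum_{u\in U:\,|u|>|z|}G(u)^2+C.
\end{equation}
Indeed, the terms with $|u|\le4|z|$ have a bounded sum by (II.1). In the others, (II.2) replaces $G(u-z)$ by $G(u)$, with errors whose sum is bounded. This proves the third claim. It also gives
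\[
2\sum_{u,u'}\alpha_u\alpha_{u'}G(u)G(u,u')\le\frac2{B^2}\sum_{u\in U}G(u)^2\Big(\sum_{u'\in U:\,|u'|>|u|}G(u')^2+C\Big)\le1+\frac CB .
\]
Replacing $G(u)$ by $G(x,u)$ on the left costs $O(\eps^2)$, by the bounds already proved.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reg}: moving a source}

\begin{Lem}\label{lem:move}
If $|x|\le r$ and $|y|\ge8^mr$, then $|p_x(y)-p_0(y)|\le C\eps\,g(y)$.
\end{Lem}

\begin{proof}
Let $\mu'$ be the measure $W(\gamma)\D\gamma$ on $\star\Rightarrow y$. By \eqref{eq:A} and \eqref{eq:star}, it has bounded mass, and
\begin{equation}\label{eq:outer}
p_x(y)=\int G_\gamma(y,x)\D\mu',\qquad\mu'[w\in\gamma]\le Cg(w-y).
\end{equation}
Apply (I.3) with $t=0$ and $s=\gamma$, and with $x$ and $y$ exchanged:
\[
\Big|G_\gamma(y,x)-\sum_u\alpha_uG_\gamma(y,u)G(u,x)\Big|^2\le Cg(y)\,\mathcal D_\gamma,
\]
where
\[
\mathcal D_\gamma\le G(y,x)-2\sum_u\alpha_uG(y,u)G_\gamma(u,x)+2\sum_{u,u'}\alpha_u\alpha_{u'}G(y,u)G(u,u')G(u',x).
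\]
By (II.2), $G(y,u)=G(y)+O(2^{-m/2}g(y))$ for $u\in U\cup\{x\}$. By \eqref{eq:hit} and \eqref{eq:alpha}, the leading terms $G(y)-2G(y)+G(y)$ cancel, and
\[
\mathcal D_\gamma\le Cg(y)\Big(\eps^2+\sum_u\alpha_uH_\gamma(u,x)\Big).
\]
For $u\in U$, \eqref{eq:outer} and \eqref{eq:conv} give $\int H_\gamma(u,x)\D\mu'\le C/(|u||y|)\le C2^{-m}g(u)$. Therefore $\int\mathcal D_\gamma\D\mu'\le C\eps^2g(y)$. By the Cauchy--Schwarz inequality,
\[
\Big|p_x(y)-\sum_u\alpha_uG(u,x)p_u(y)\Big|\le C\eps\,g(y).
\]
By \eqref{eq:crude} and \eqref{eq:alpha}, the sum changes by $O(\eps^2g(y))$ when $x$ is replaced by $0$. Comparing the cases $x$ and $0$ completes the proof.
\end{proof}

Proposition~\ref{prop:reg} is the case $r=1$ and $m=m_2$, for which $C\eps\le\eta$.

\subsection{Separating two defects}

The next lemma shows that a defect near $x$ and a defect near $y$ act on the two-point function through separate factors.

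\begin{Lem}\label{lem:factor}
Let $|x|\le r$. Let $\mu$ be a measure on defects $t$, of mass at most $\Psi$. Let $\mu'$ be a finite measure on pairs $(t',y)$, and put $F(u)=\int G_{t'}(u,y)\D\mu'$. Suppose that there are $\Phi>0$ and $\delta\in[0,1]$ such that $F(x)\le\Phi$ and, for all $u\in U$,
\begin{gather}
|F(u)-F(x)|\le C\delta\,\Phi,\label{eq:h1}\\
E(u):=\iint\big[g(x-u)H_t(u,y)+H_{t'}(x,u)g(u-y)\big]\D\mu\D\mu'\le C2^{-m}\Psi\Phi\,g(u).\label{eq:h2}
\end{gather}
Then
\[
\Big|\iint G_{t+t'}(x,y)\D\mu\D\mu'-F(x)\sum_u\alpha_u\int G_t(x,u)\D\mu\Big|\le C(\eps+\sqrt\delta)\Psi\Phi .
\]
\end{Lem}

\begin{proof}
Apply (I.3) to the defects $t'$ and $t'+t$. In the last term of $\mathcal D$, bound $G_{t'}(x,u)G_{t+t'}(u,u')$ by $G(x,u)G(u,u')$. In the middle term, \eqref{eq:hit} gives
\[
G_{t'}(x,u)G_{t+t'}(u,y)\ge G(x,u)G_{t'}(u,y)-Cg(x-u)H_t(u,y)-CH_{t'}(x,u)g(u-y).
\]
If $|\mu|$ is the mass of $\mu$, it follows that
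\begin{align*}
\iint\mathcal D\D\mu\D\mu'\le|\mu|\Big[&F(x)-2\sum_u\alpha_uG(x,u)F(u)\\
&+2\sum_{u,u'}\alpha_u\alpha_{u'}G(x,u)G(u,u')F(u')\Big]+C\sum_u\alpha_uE(u).
\end{align*}
By \eqref{eq:h1}, \eqref{eq:h2} and Lemma~\ref{lem:alpha}, this is at most $C(\eps^2+\delta)\Psi\Phi$. The Cauchy--Schwarz inequality now yields
\[
\Big|\iint\Big[G_{t+t'}(x,y)-\sum_u\alpha_uG_{t+t'}(x,u)G_{t'}(u,y)\Big]\D\mu\D\mu'\Big|\le C(\eps+\sqrt\delta)\Psi\Phi .
\]
By \eqref{eq:hit}, replacing $G_{t+t'}(x,u)$ by $G_t(x,u)$ costs at most $C\sum_u\alpha_uE(u)\le C\eps^2\Psi\Phi$. The integral over $\mu'$ in the sum then produces $F(u)$. Replacing it by $F(x)$ costs at most $C\delta\Psi\Phi$.
\end{proof}

One case will be used twice. Take $t'=0$ and $y=\star$, that is, $\mu'=R^{-2}\sum_{y\in\Lambda_R}\delta_{(0,y)}$. By \eqref{eq:star}, we may take $\Phi=C$ and $\delta=2^{-m}$, and $F(x)=\kappa+O(2^{-m})$. So if
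\begin{equation}\label{eq:h3}
\sum_w\mu[w\in t]\,g(w-u)\le C2^{-m}\Psi\qquad(u\in U),
\end{equation}
then
\begin{equation}\label{eq:onedefect}
\Big|\int G_t(x,\star)\D\mu-\kappa\sum_u\alpha_u\int G_t(x,u)\D\mu\Big|\le C\eps\Psi .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:density}: density at intermediate scales}

Take $m=m_1$, so that $\eps\le a^{3/2}$. Let $\mu$ be the measure $W(\gamma)\D\gamma$ on $\star\Rightarrow0$, and let $t$ be the restriction of the defect $\gamma$ to $\Lambda_r$. The mass of $\mu$ is bounded, and reversal gives
\[
\mu[w\in\gamma]\le\sum_{v\sim0}p_v(w)\le Cg(w).
\]
The left-hand side of \eqref{eq:h3} is thus at most $Cr^2g(u)\le C4^{-m}$. By \eqref{eq:A}, (I.1) and \eqref{eq:onedefect},
\[
X=\int G_\gamma(0,\star)\D\mu\le\int G_t(0,\star)\D\mu\le C\sum_u\alpha_u\int G_t(0,u)\D\mu+C\eps .
\]
We restore the part of $\gamma$ outside $\Lambda_r$ by means of \eqref{eq:hit}:
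\[
\int G_t(0,u)\D\mu\le A(\star,0,u)+C\sum_{|z|>r}g(z)G(z,u)\sum_{v\sim0}p_v(z).
\]

For the first term, translation and reflection give $A(\star,0,u)=p_0(u)+O(g(u)|u|/R)$. Indeed, the two sums over the distant endpoint differ in $O(|u|R^3)$ terms, each at most $Cg(u)R^{-4}$. After summation against $\alpha_u$, the error is $O(m2^{-m})$. In the main part we use $\alpha_u\le Cg(u)$.

For the second term, when $|z|\le8^mr$ we use $\sum_u\alpha_uG(z,u)\le C$. The remaining $z$ contribute at most
\[
C\sum_{|z|>8^mr}g(z)^3\sum_u\alpha_u\le C(8^mr)^{-2}(4^mr)^2=C4^{-m}.
\]
Altogether,
\[
a\le X\le C\sum_{r<|z|\le8^mr}g(z)\Big(p_0(z)+\sum_{v\sim0}p_v(z)\Big)+Ca^{3/2}.
\]
Since $a\to0$ as $R\to\infty$, this proves the proposition.\qed

\subsection{Proof of Proposition~\ref{prop:dec}: decoupling of scales}

Take $m=m_2$ and $r=|z|$. In $p_v(z,z')$, the pairs of visits in which $z'$ precedes $z$ contribute at most $Cg(z')^2\le C2^{-m}g(z)g(z')$. For the other pairs, we cut before the visit to $z$, reverse the rest of the walk, and cut before the visit to $z'$. Their contribution is
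\[
M=\int_{v\Rightarrow z}\int_{\star\Rightarrow z'}W(\gamma+\gamma')\,G_{\gamma+\gamma'}(z,z')\D\gamma'\D\gamma .
\]
Let $\mu$ and $\mu'$ be the measures $W(\gamma)\D\gamma$ on $v\Rightarrow z$ and $W(\gamma')\D\gamma'$ on $\star\Rightarrow z'$. Their masses are at most $\Psi=Cg(z)$ and $C$, and
\[
\mu[w\in\gamma]\le Cg(w-v)g(w-z),\qquad\mu'[w\in\gamma']\le Cg(w-z').
\]
By \eqref{eq:conv}, $(\mu\otimes\mu')[\gamma\cap\gamma'\ne\emptyset]\le C/(|z||z'|)\le C2^{-m}g(z)$. Hence \eqref{eq:product} gives
\begin{equation}\label{eq:M}
M\le\iint G_{\gamma+\gamma'}(z,z')\D\mu\D\mu'+C2^{-m}g(z)g(z').
\end{equation}

We apply Lemma~\ref{lem:factor} with $x=z$ and $y=z'$. Here $F(u)=p_u(z')$ and $\Phi=Cg(z')$. Lemma~\ref{lem:move}, used with $4^mr$ in place of $r$, shows that $|F(u)-p_0(z')|\le C\eps g(z')$ for all $|u|\le4^mr$. So \eqref{eq:h1} holds with $\delta=\eps$. For $u\in U$, \eqref{eq:conv} gives
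\begin{gather}
\sum_w\mu[w\in\gamma]\,g(w-u)\le\frac C{|z||u|}\le C2^{-m}g(z),\label{eq:inner}\\
\int H_{\gamma'}(z,u)\D\mu'\le\frac C{|u||z'|}\le C2^{-m}g(u).\notag
\end{gather}
We also have $\int H_\gamma(u,z')\D\mu\le C2^{-m}g(z)g(z')$. To see this, use \eqref{eq:inner} for the sites $w$ with $|w-z'|\ge|z'|/2$, and note that the other sites contribute $O(|z'|^{-4})$. These bounds imply \eqref{eq:h2}. With $q=\sum_u\alpha_u\int G_\gamma(z,u)\D\mu\le Cg(z)$, we conclude that
\begin{equation}\label{eq:M2}
\iint G_{\gamma+\gamma'}(z,z')\D\mu\D\mu'\le q\,p_0(z')+C\sqrt\eps\,g(z)g(z').
\end{equation}

It remains to identify $q$. The bound \eqref{eq:inner} is the hypothesis \eqref{eq:h3}, and $\int G_\gamma(z,\star)\D\mu=p_v(z)$. By \eqref{eq:onedefect} and Lemma~\ref{lem:move},
\[
\kappa q\le p_v(z)+C\eps g(z)\le p_0(z)+C\eps g(z).
\]
With \eqref{eq:M} and \eqref{eq:M2}, this proves the proposition with $C\sqrt\eps/a$ in place of $\eta$. Since $\sqrt\eps\le Ca^{-3/4}J^{-1/16}$, that quantity is at most $\eta$ for large $R$.\qed

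\section{Applications}\label{sec:appl}

We fix $\nu$ and $0<\beta<\beta_c$. All constants in this section are absolute.

\subsection{The random walk representation}

Identify $\R^2$ with $\mathbb C$ and set $\phi=\sqrt{\beta/2}\,\varphi$. The interaction becomes $\sum_{\{x,y\}}(\phi_x\bar\phi_y+\bar\phi_x\phi_y)$. The single-spin measure is now uniform on a circle $|\phi|^2=\rho$, or is of $|\varphi|^4$ type with new values of $\lambda,\mu$. The statements to be proved are unaffected by this rescaling, and from now on $\chi$, $\chi_4$ and $\Sigma_L$ refer to $\phi$.

For $s\ge0$, let $\nu_s$ be the uniform probability measure on $|\phi|^2=(\rho-s)_+$ in the XY case. In the $|\varphi|^4$ case, let
\[
\nu_s(\mathrm d\phi)=e^{-\lambda(|\phi|^2+s)^2-\mu(|\phi|^2+s)}\D\phi .
\]
For a defect $t$ and a box $\Lambda$, let $Z_{\Lambda,t}$ and $\langle\cdot\rangle_{\Lambda,t}$ be the partition function and the expectation with single-spin measure $\nu_{t_x}$ at $x$. Put
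\[
W^\Lambda_t(s)=Z_{\Lambda,t+s}/Z_{\Lambda,t},
\]
multiplied in the XY case by the indicator that $s_x\le(\rho-t_x)_+$ for all $x$. This satisfies \eqref{eq:cocycle}.

For a single spin,
\[
\int\phi\,F\D\nu_t=\int\mathrm ds\int\partial_{\bar\phi}F\D\nu_{t+s},
\]
where $s$ ranges over $(0,(\rho-t)_+)$ in the XY case and over $(0,\infty)$ otherwise. For the circle, it suffices to check this on the monomials $\phi^k\bar\phi^{k+1}$. Iteration gives the expansion of \cite{BFS}:
\begin{equation}\label{eq:BFS}
\Big\langle\prod_{i=1}^n\phi_{x_i}\bar\phi_{y_i}\Big\rangle_{\Lambda,t}
=\sum_{\pi\in\mathfrak S_n}\int_{x_1\to y_{\pi(1)}}\!\!\cdots\int_{x_n\to y_{\pi(n)}}W_t^\Lambda(\omega_1+\dots+\omega_n)\prod_i\mathrm d\omega_i ,
\end{equation}
with all walks in $\Lambda$. In particular, $G^\Lambda_t(x,y)=\langle\phi_x\bar\phi_y\rangle_{\Lambda,t}$. The expansion holds on any finite graph with ferromagnetic couplings, each step being weighted by its coupling.

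We use two further classical facts.
\begin{itemize}
\item \emph{Ginibre's inequality} \cite{Gin}. For unit spins $e^{i\theta_x}$ on a finite graph with weight $\exp\sum_eK_e\cos\nabla_e\theta$, where $K_e\ge0$, the expectation of $e^{ik\cdot\theta}$ is non-negative and increasing in each $K_e$, for every integer vector $k$.
\item \emph{Rotator approximation} \cite{DN}. Give $N$ unit spins the weight $\exp\big((N^{-1}-\mu c_N^2)|\sum_i\sigma_i|^2\big)$, where $c_N=c(\lambda)N^{-3/4}$ for a suitable $c(\lambda)$. If every spin of a finite $|\varphi|^4$ model is replaced by such a block variable $c_N\sum_i\sigma_i$, with $\mu$ allowed to depend on the site, then all correlation functions converge as $N\to\infty$ to those of the $|\varphi|^4$ model.
\end{itemize}

\subsection{Verification of Assumption~\ref{ass:I}}

We work in a box first, and drop $\Lambda$ from the notation.

\begin{proof}[Proof of \textup{(I.1)} and \textup{(I.2)}]
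In the XY model, a defect shortens the spins, and so lowers the couplings between their angles. In the $|\varphi|^4$ model, it replaces $\mu$ by $\mu+2\lambda t_x$, and so lowers the couplings inside the blocks of the approximation. In both cases (I.1) follows from Ginibre's inequality.

Where $W_t(s)$ is positive, the derivative $\partial_{s_x}\log W_t(s)$ equals, in the two cases,
\begin{equation}\label{eq:logder}
-\frac1{\rho-t_x-s_x}\sum_{v\sim x}G_{t+s}(x,v)\qquad\text{and}\qquad-\mu-2\lambda\big(t_x+s_x+G_{t+s}(x,x)\big).
\end{equation}
By (I.1), both expressions increase when a defect $s'$ with $s'_x=0$ is added to $t$. Integrating from $0$ to $s$ gives (I.2).
\end{proof}

From \eqref{eq:BFS} and (I.1), we obtain the Gaussian inequality
\begin{equation}\label{eq:gauss}
\langle\phi_x\phi_y\bar\phi_u\bar\phi_{u'}\rangle_t\le G_t(x,u)G_t(y,u')+G_t(x,u')G_t(y,u).
\end{equation}

\begin{proof}[Proof of \textup{(I.3)}]
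Consider two independent systems of unit spins on a finite graph, with angles $\theta,\theta'$, couplings $K_e\ge K'_e\ge0$, and expectations $\langle\cdot\rangle,\langle\cdot\rangle'$. If $\vartheta,\psi$ are independent uniform angle fields, then so are $\theta=\vartheta-\psi$ and $\theta'=\vartheta+\psi$. In these variables the joint weight is
\[
\mathcal K(\vartheta,\psi)=\exp\sum_e\big[(K_e+K'_e)\cos\nabla_e\vartheta\cos\nabla_e\psi+(K_e-K_e')\sin\nabla_e\vartheta\sin\nabla_e\psi\big].
\]
The exponent is a positive semi-definite kernel in $(\vartheta,\psi)$, and therefore so is $\mathcal K$. Hence
\[
(F,F')=\frac{\iint F(\vartheta)\overline{F'(\psi)}\,\mathcal K(\vartheta,\psi)\D\vartheta\D\psi}{\iint\mathcal K(\vartheta,\psi)\D\vartheta\D\psi}
\]
is a positive semi-definite Hermitian form. For characters $e_k(\vartheta)=e^{ik\cdot\vartheta}$ with $k\equiv l\pmod 2$,
\begin{equation}\label{eq:form}
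(e_k,e_l)=\big\langle e^{i\frac{k+l}2\cdot\theta}\big\rangle\,\big\langle e^{i\frac{k-l}2\cdot\theta'}\big\rangle' .
\end{equation}

\emph{The XY model.} Let $r_z\ge r'_z$ be the spin lengths for the defects $t$ and $t+s$, and take $K,K'$ to be the corresponding couplings. If $r_xr_y=0$, all terms in (I.3) vanish. Otherwise, let
\[
\mathbf a=r'_x\sqrt{r_y/r_x}\;e_{\delta_y-\delta_x},\qquad
\mathbf b=r'_y\sqrt{r_x/r_y}\;e_{\delta_x-\delta_y},\qquad
\mathbf c_u=\sqrt{r_xr_y}\;r_ur'_u\;e_{\delta_x+\delta_y-2\delta_u}.
\]
By \eqref{eq:form}, both $(\mathbf a,\mathbf a)$ and $(\mathbf b,\mathbf b)$ are at most $G_t(x,y)$, and
\begin{align*}
(\mathbf a,\mathbf b)&=G_{t+s}(x,y),&(\mathbf a,\mathbf c_u)&=G_{t+s}(x,u)G_t(u,y),\\
(\mathbf b,\mathbf c_u)&=G_t(x,u)G_{t+s}(u,y),&(\mathbf c_u,\mathbf c_{u'})&=\langle\phi_x\phi_y\bar\phi_u\bar\phi_{u'}\rangle_t\,G_{t+s}(u,u').
\end{align*}
Let $\mathbf v=\mathbf b-\sum_u\alpha_u\mathbf c_u$. By \eqref{eq:gauss}, $0\le(\mathbf v,\mathbf v)\le\mathcal D$. Now (I.3) follows from $|(\mathbf a,\mathbf v)|^2\le(\mathbf a,\mathbf a)(\mathbf v,\mathbf v)$.

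\emph{The $|\varphi|^4$ model.} For large $N$, the approximations with defects $t$ and $t+s$ are two systems of unit spins with $K\ge K'\ge0$. Apply the preceding argument, with all lengths equal to $1$, to a spin $i$ of the block at $x$ and a spin $j$ of the block at $y$. Give the weight $c_N^2N\alpha_u$ to each spin of the block at $u$. Then average over $i$ and $j$, using the Cauchy--Schwarz inequality. By permutation symmetry within blocks, the average over $i$ of the correlation between $i$ and any given spin equals the two-point function of the two blocks divided by $(c_NN)^2$. The same is true for $j$. The powers of $c_NN$ cancel, leaving (I.3) for the block variables. Finally, let $N\to\infty$.
\end{proof}

\paragraph{Infinite volume.}
As $\Lambda\uparrow\Z^4$, the correlation functions increase to their limits. By \eqref{eq:logder}, $W^\Lambda_t(s)$ decreases to a limit $W_t(s)$, which is a weight system. The expansion \eqref{eq:BFS} passes to the limit. For walks confined to a fixed box $\Lambda_n$, this is dominated convergence. The other terms have total weight $O(1/n)$, uniformly in $\Lambda$, by \eqref{eq:A} and the bound (II.1) proved in Appendix~\ref{app:G}. Thus $G(x,y)=\langle\phi_x\bar\phi_y\rangle$, and Assumption~\ref{ass:I} holds on $\Z^4$.

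\medskip
We record one more consequence of the expansion. Cutting off the first holding time of a walk and using (I.1) gives $\chi\le G(0)(1+8\chi)$. Therefore
\begin{equation}\label{eq:G0}
G(0)\ge\tfrac19\min\{1,\chi\}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main} and its corollaries}

By Appendix~\ref{app:G}, Assumption~\ref{ass:II} holds with an absolute constant $C_0$, so Theorem~\ref{thm:box} applies.

\begin{Lem}\label{lem:relative}
For $L\ge3$, we have $\mathcal I_L\le C\,\Sigma_L^2(\log\log L)^{-c}$.
\end{Lem}

\begin{proof}
If $\chi\le1$, then \eqref{eq:tree} and \eqref{eq:G0} give $\mathcal I_L\le CL^4\chi^2\le CL^4G(0)^2\le CL^{-4}\Sigma_L^2$.

Suppose that $\chi\ge1$, and let $b=\chi_L/L^2$. By (II.3) and \eqref{eq:G0}, for $|z|\le3L$ the sums of $G(x,z)$ and $\tG(x,z)$ over $x\in\Lambda_L$ are at most $CbL^2$. For $|z|>3L$ they are at most $CbL^4g(z)$, by (II.3) and \eqref{eq:pointwise} below. Hence \eqref{eq:tree} gives $\mathcal I_L\le Cb^4L^{12}$. The geometric mean of this bound and Theorem~\ref{thm:box} is $\mathcal I_L\le Cb^2L^{12}(\log\log L)^{-c/2}$. Finally, $\Sigma_L\ge cL^4\chi_L=cbL^6$.
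\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Let $\beta<\beta_c$ and consider the term of \eqref{eq:BFS} in which $x_i$ is paired with $y_i$. By (I.1), it is at most $\prod_iG(x_i,y_i)$. By \eqref{eq:cocycle} and (I.2), we have $W(\sum_i\omega_i)\ge\prod_iW(\omega_i)$ when the walks are pairwise disjoint. Therefore this term differs from $\prod_iG(x_i,y_i)$ by at most
\begin{equation}\label{eq:wick}
\sum_{i<j}I(x_i,y_i;x_j,y_j)\prod_{k\ne i,j}G(x_k,y_k).
\end{equation}
The other permutations are treated in the same way.

We have $T=\frac12\Sigma_L^{-1/2}\sum_x(\bar f_x\phi_x+f_x\bar\phi_x)$. Only monomials with equally many factors $\phi$ and $\bar\phi$ have non-zero expectation. So the odd moments of $T$ vanish, and \eqref{eq:wick} gives
\[
\Big|\langle T^{2n}\rangle-(2n-1)!!\,\langle T^2\rangle^n\Big|\le\frac{(2n)!}{4^nn!}\binom n2\frac{\mathcal I_L}{\Sigma_L^2}
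\le\frac{(2n)!}{4^nn!}\binom n2\frac{C}{(\log\log L)^c}.
\]
The resulting bound on moments extends to $\beta=\beta_c$. Indeed, the correlation functions are increasing in both $\beta$ and the volume, and hence are left-continuous in $\beta$. Multiplying by $|\zeta|^{2n}/(2n)!$ and summing over $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:limit}}]
Let $f$ be supported in $[-K,K]^4$, with $K$ an integer. Covering $\Lambda_{KL}$ by translates of $\Lambda_L$ gives $\Sigma_{KL}\le CK^8\Sigma_L$. Thus the variance $\sigma_k^2$ of $\Phi_k(f)$ is bounded. Theorem~\ref{thm:main} at scale $KL_k$ shows that $\langle e^{is\Phi_k(f)}\rangle-e^{-s^2\sigma_k^2/2}\to0$ for every real $s$. Since $\Phi_k$ is linear in $f$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:coupling}}]
By the bounds leading to \eqref{eq:wick}, and by \eqref{eq:tree},
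\begin{equation}\label{eq:chi4}
0\le\chi_4\le2\sum_{y,x',y'}I(0,y;x',y')\le2(1+8\chi)^2\chi^2 .
\end{equation}
This suffices if $\chi\le1$, so let $\chi\ge1$. Markov's inequality gives $\sum_{|x|>n}G(x)\le\chi\xi_2^2/n^2$. With (II.1), it follows that $\chi\le C\xi_2^2$.

Let $K\ge1$ and $L=\lceil K\xi_2\rceil$. By translation invariance, the terms of \eqref{eq:chi4} with $y,x',y'\in\Lambda_L$ sum to at most $CL^{-4}\mathcal I_{2L}$. For the other terms, one of the four factors in \eqref{eq:tree} joins points at distance more than $L/2$. They sum to at most $C\chi^4K^{-2}$. By Theorem~\ref{thm:box},
\[
\chi_4\le C\xi_2^8\big(K^8(\log\log\xi_2)^{-c}+K^{-2}\big).
\]
Optimise over $K$, and take the geometric mean with the bound $\chi_4\le C\chi^4$ from \eqref{eq:chi4}.
\end{proof}

\appendix

\section{Two-point function estimates}\label{app:G}

We verify Assumption~\ref{ass:II} for $\beta<\beta_c$. The arguments are adapted from those given for one component in \cite[Section~5]{ADC}. In this regime the two-point function decays exponentially, and has the same limit under free and periodic boundary conditions \cite{Sim,Riv}. We use three classical facts.
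\begin{itemize}
\item The \emph{infrared bound} \cite{FSS}: $0\le\widehat G(k)\le C|k|^{-2}$ for $k\in[-\pi,\pi]^4$. In our normalisation, $C$ is absolute.
\item The \emph{Messager--Miracle-Sol\'e inequalities} \cite{MMS,Heg}: $G(ne_1)$ is decreasing in $n\ge0$, and $G(|x|_1e_1)\le G(x)\le G(|x|e_1)$. They pass from rotators to the $|\varphi|^4$ model by approximation.
\item \emph{Reflection positivity} \cite{FILS}, for the planes $x_1\in\frac12\Z$ and the plane $x_1=x_2$.
\end{itemize}

\paragraph{Proof of (II.1).}
We have $\Sigma_n=(2\pi)^{-4}\int\widehat G\,|\widehat{\1}_{\Lambda_n}|^2\D k$ and $cn^4\chi_n\le\Sigma_n\le Cn^4\chi_{2n}$. The infrared bound gives $G(0)\le C$ and $\Sigma_n\le Cn^6$, so $\chi_n\le Cn^2$. Since $G(x)\le G(y)$ whenever $|y|_1\le|x|$,
\begin{equation}\label{eq:pointwise}
G(x)\le C\chi_{|x|}/|x|^4\le Cg(x)\qquad(x\ne0).
\end{equation}

\paragraph{Moment representations.}
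Fix $k_\perp$ and let $u_n=\sum_{x_\perp}G(n,x_\perp)e^{ik_\perp\cdot x_\perp}$. Reflection positivity through sites and through bonds shows that the matrices $(u_{i+j})_{i,j\ge0}$ and $(u_{i+j+1})_{i,j\ge0}$ are positive semi-definite. As $u_n\to0$, there is a positive measure $\varrho$ on $[0,1)$ with $u_n=\int\tau^{|n|}\D\varrho(\tau)$. Hence
\begin{equation}\label{eq:spectral}
\widehat G(k)=\int\frac{1-\tau^2}{(1-\tau)^2+2\tau(1-\cos k_1)}\D\varrho(\tau).
\end{equation}
So $\widehat G$ is decreasing in each $|k_j|$, and $(1-\cos k_1)\widehat G(k)$ is increasing in $|k_1|$. Integration over $k_\perp$ also shows that $G(ne_1)$ is convex in $n\ge0$.

Similarly, let $v_n$ be the sum of $G(x)e^{i(s(x_1+x_2)/2+k_3x_3+k_4x_4)}$ over the layer $x_1-x_2=n$. The diagonal reflection shows that $(v_{i+j})_{i,j\ge0}$ is positive semi-definite, so $(v_{2n})_{n\ge0}$ is a moment sequence on $[0,1)$. With $k_1=(s+q)/2$ and $k_2=(s-q)/2$,
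\[
2\sum_nv_{2n}e^{inq}=\widehat G(k)+\widehat G(k+\pi e_1+\pi e_2).
\]
As in \eqref{eq:spectral}, this is decreasing in $|q|\le\pi$. For $|k|_1\le1$, the second term is bounded by the infrared bound. Thus $\widehat G(k)\ge\widehat G(k_1+k_2,0,k_3,k_4)-C$ when $k_1,k_2\ge0$. Three such steps give
\begin{equation}\label{eq:axis}
\widehat G(k)\ge\widehat G(|k|_1e_1)-C\qquad(|k|_1\le1).
\end{equation}

\paragraph{Proof of (II.2).}
We may assume that $y_1=|y|=n\ge4$. Reflect in the plane $x_1=j$, where $j=\lfloor n/2\rfloor$. The Cauchy--Schwarz inequality for reflection positivity, applied to $\phi_u-\phi_0$ and $\phi_y$, gives
\begin{align*}
|G(y-u)-G(y)|^2&\le Cn^{-2}\big[G((2j-2u_1)e_1)+G(2je_1)-2G(2j-u_1,u_\perp)\big]\\
&\le Cn^{-2}\big[G((2j-2|u|)e_1)-G((2j+4|u|)e_1)\big].
\end{align*}
By convexity and (II.1), the last bracket is at most $C|u|n^{-3}$.

\paragraph{Proof of (II.3).}
If $\chi\le1$, then $\chi_N\le\chi\le9\chi_n$ by \eqref{eq:G0}. Let $\chi\ge1$, so that $G(0)\ge1/9$, and put $h(n)=n^{-2}\widehat G(e_1/n)$. The monotonicity properties which follow from \eqref{eq:spectral} give $h(N)\le Ch(n)$ for $N\ge n$, and
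\[
\widehat G(k)\le\widehat G(|k|e_1)\le Ch(N)\max\{N^2,|k|^{-2}\}.
\]
Hence $\Sigma_N\le CN^6h(N)$. In the other direction, restrict the integral for $\Sigma_n$ to $|k|_1\le1/n$ and use \eqref{eq:axis}. This gives $\Sigma_n\ge cn^4(n^2h(n)-C)$. Since also $\Sigma_n\ge n^4/9$, we get $n^6h(n)\le C\Sigma_n$. Therefore
\[
\Sigma_N/N^6\le C\Sigma_n/n^6\qquad(1\le n\le N).
\]
Using this with $\lfloor n/2\rfloor$ in place of $n$ proves (II.3) for $n\ge2$. For $n=1$, use $\chi_N\le CN^2$ and $\chi_1\ge1/9$.

\section{Convolution estimate}\label{app:conv}

We prove \eqref{eq:conv}. Label the points so that $1\vee|x_1-x_2|=d_-$. If $d_+$ is bounded, the claim follows from the summability of $g^3$. Otherwise, $x_3$ is at distance at least $d_+/2$ from both $x_1$ and $x_2$. The regions $|w-x_3|\le d_+/4$ and $|w-x_1|\ge4d_+$ each contribute $O(d_+^{-2})$. The remaining sites contribute at most
\[
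Cd_+^{-2}\sum_{|w-x_1|\le4d_+}g(w-x_1)g(w-x_2)\le Cd_+^{-2}\log\frac{2d_+}{d_-}\le\frac C{d_-d_+}.
\]

\end{document}
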